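\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{openprob}{Open Problem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\eps{\epsilon}
\def\lam{\lambda}
\def\Lam{\Lambda}
\def\vp{\varphi}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cN{\mathcal N}
\def\cT{\mathcal T}
\def\one{\mathbf 1}
\def\dex{\partial^{\mathrm{ex}}}
\DeclareMathOperator{\rim}{rim}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Algorithmic Pirogov--Sinai theory with residual entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

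\begin{abstract}
We give an FPTAS and an efficient sampling algorithm for every spin system with a symmetric nearest-neighbor interaction on the torus $(\Z/n\Z)^d$, $n$ even, once $d$ exceeds a constant depending on the system. The system may have infinitely many ground states, and we assume no Peierls condition and no symmetry or stability of its phases. The algorithms work under an explicit condition that also covers the classical low-temperature regimes in all dimensions $d\ge2$. They apply to proper $q$-colorings when $d\ge Cq\log q$, which solves a problem of Helmuth, Perkins and Regts for even $n$. For fixed $q$ and large $d$ they apply to the Potts model of either sign whenever $|\beta|\ge C_q(\log d)/d$. Both ranges are within a logarithmic factor of the uniqueness regime.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Helmuth, Perkins and Regts~\cite{HPR} turned the contour expansions of Pirogov--Sinai theory into counting and sampling algorithms for low-temperature lattice models. Their main examples are the ferromagnetic Potts model at large inverse temperature and the hard-core model at large fugacity. On the torus $\T^d_n=(\Z/n\Z)^d$ their theorem has three hypotheses: there are finitely many ground states, the Peierls condition holds, and every ground state is stable. It also requires the error to be at least $e^{-cn}$.

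The first hypothesis excludes models with residual entropy, such as the antiferromagnetic Potts model with $q\ge3$ and its zero-temperature limit, the uniform distribution on proper colorings. Finding algorithms for colorings of $\T_n^d$ in large dimension is an open problem in~\cite[Section~7.1]{HPR}. We show that in large dimension all of these restrictions can be dropped.

A \emph{spin system} consists of a set $S$ of $q\ge2$ spins, activities $\lam_i>0$, and a nonzero symmetric matrix $A$ with nonnegative entries. On a finite graph $(V,E)$, a configuration $\sigma\in S^V$ has weight
\[
w(\sigma)=\prod_{v\in V}\lam_{\sigma_v}\prod_{uv\in E}A(\sigma_u,\sigma_v).
\]
The partition function is $Z=\sum_\sigma w(\sigma)$, and the Gibbs measure is $\mu=w/Z$.

\begin{theorem}\label{thm:pitch}
For every spin system there is a $d_0$ such that, for each $d\ge d_0$, the system has an FPTAS and an efficient sampling algorithm on the tori $\T_n^d$ with $n$ even. For proper $q$-colorings one can take $d_0=O(q\log q)$.
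\end{theorem}

Here and below the system and the dimension are fixed, and the input is the graph together with an error $\eps\in(0,1)$.

\begin{defn}
An \emph{FPTAS} is a deterministic algorithm that outputs $\hat Z$ with $e^{-\eps}\le\hat Z/Z\le e^{\eps}$. An \emph{efficient sampling algorithm} outputs a configuration whose law is within total variation distance $\eps$ of $\mu$. Both must run in time polynomial in $|V|$ and $1/\eps$.
\end{defn}

Theorem~\ref{thm:pitch} follows from a quantitative result that holds for all $d\ge2$. We first state that result for the Potts model.

\subsection{The Potts model}

The $q$-state Potts model gives a coloring with $k$ monochromatic edges the weight $e^{\beta k}$. We allow $\beta\in[-\infty,\infty)$. Negative $\beta$ is the antiferromagnet, and $\beta=-\infty$ gives proper colorings.

\begin{theorem}\label{thm:potts}
There is an absolute constant $C$ with the following property. Let $d,q\ge2$ and
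\[
|\beta|\ge C\log(qd)\min\Big\{1,\frac{q\log q}{d}\Big\}.
\]
If $\beta<0$, suppose also that $d\ge Cq\log q$. Then the $q$-state Potts model has an FPTAS and an efficient sampling algorithm on $\T_n^d$ for even $n$.
\end{theorem}

The antiferromagnet satisfies Dobrushin's uniqueness condition if $q>4d$ or $|\beta|\le q/(4d+2)$; see~\cite{PS2}. An expansion around ordered phases can therefore improve its two conditions by logarithmic factors at most.

\subsubsection{Related results}

For the ferromagnet, Borgs, Chayes, Helmuth, Perkins and Tetali~\cite{BCHPT} extended the algorithms of~\cite{HPR} to all $\beta\ge0$ when $q$ is large in terms of $d$. Gheissari and Sinclair~\cite{GS} gave samplers running in nearly linear time for $\beta<\beta_c$ and for sufficiently large $\beta$. These results include odd $n$, which we do not treat. Both use the random-cluster representation of the ferromagnet.

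For the antiferromagnet, Peled and Spinka proved long-range order for colorings when $d\ge Cq^{10}\log^3q$~\cite{PS1}. They extended this to $|\beta|\ge Cq^2d^{-1/4}\log^{3/2}d$ when $d\ge Cq^{12}\log^6q$~\cite{PS2}. These papers do not give algorithms, and we know of no earlier polynomial-time algorithm on $\T^d_n$ in the ordered regime of the antiferromagnet with $q\ge3$. On general bipartite graphs of bounded degree, approximate counting for these models has recently been shown to be NP-hard~\cite{NP}.

\subsection{General spin systems}\label{sec:general}

Scale $A$ so that its largest entry is $1$. For $P\subseteq S$ put $\lam(P)=\sum_{i\in P}\lam_i$ and
\[
P^*=\{j\in S: A(i,j)=1\text{ for all }i\in P\}.
\]
The set $P$ is \emph{closed} if $P=P^{**}$. It is a \emph{side} if, in addition, $P$ and $P^*$ are nonempty. A \emph{pattern} is a pair $\vp=(P,P^*)$ with $P$ a side, and its \emph{weight} is $\lam(P)\lam(P^*)$. Write $\vp(v)=P$ for even vertices $v$ and $\vp(v)=P^*$ for odd ones. A configuration \emph{follows} $\vp$ at $v$ if $\sigma_v\in\vp(v)$. Otherwise $v$ is a \emph{$\vp$-defect}.

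Our hypothesis involves three parameters:
\[
\delta_0=\min_{\text{sides }P'\subsetneq P}\log\frac{\lam(P)}{\lam(P')},\qquad
b=\min_{A(i,j)<1}\log\frac1{A(i,j)},\qquad
M=\frac{\lam(S)}{\min_i\lam_i}.
\]
An empty minimum is $\infty$. Thus $\delta_0,b\in(0,\infty]$ and $M\ge q$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. If $d\ge2$ and
\begin{equation}\label{eq:cond}
\delta_0\ge C\,\frac{\log(qd)}{d},\qquad
b\ge C\log(Md)\min\Big\{1,\frac{M\log M}{d}\Big\},
\end{equation}
then the spin system has an FPTAS and an efficient sampling algorithm on $\T_n^d$ for even $n$.
\end{theorem}

Every fixed system satisfies~\eqref{eq:cond} for large $d$. The condition also covers both examples of~\cite{HPR} in each dimension $d\ge2$. Indeed, the ferromagnetic Potts model has $\delta_0=\infty$ and $b=\beta$, while the hard-core model at fugacity $\lam$ has $\delta_0=\log(1+\lam)$ and $b=\infty$. No gap between the weights of different patterns is required, and the algorithms need not be told which patterns contribute to $Z$.

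There is also a version with boundary conditions. A \emph{region} is a finite set $\Lam\subset\Z^d$ such that $\Lam$ and $\Lam^c$ are connected. The \emph{padded boundary condition} $\vp$ requires $\sigma\in S^\Lam$ to follow $\vp$ within graph distance $40$ of $\Lam^c$.

\begin{theorem}\label{thm:region}
Under~\eqref{eq:cond} there is a pattern $\vp$ for which the system has an FPTAS and an efficient sampling algorithm on all regions with padded boundary condition $\vp$. In the setting of Theorem~\ref{thm:potts}, one can take any monochromatic pattern if $\beta>0$, and any partition of the colors into parts of sizes $\lfloor q/2\rfloor$ and $\lceil q/2\rceil$ if $\beta<0$.
\end{theorem}

\subsubsection{Related results}

Expansions around patterns give algorithms on bipartite expanders, by work of Jenssen, Keevash and Perkins~\cite{JKP} and of Galanis, Goldberg and Stewart~\cite{GGS}. For weighted homomorphisms from tori of fixed side length with $d\to\infty$, Jenssen and Keevash~\cite{JK} obtained convergent expansions, refining results of Engbers and Galvin~\cite{EG}. When $d$ is fixed and $n\to\infty$, droplets of other phases with small surface-to-volume ratio must also be controlled. In that setting Peled and Spinka~\cite{PS2} proved long-range order for large $d$, assuming that all patterns of largest weight are related by symmetries.

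For the hard-core model, Hadas and Peled~\cite{HP} proved long-range order for $\lam\ge C(\log d)/d$, and Keevash~\cite{Kee} determined the asymptotic threshold. Cannon, Helmuth and Perkins~\cite{CHP} extended the large-fugacity algorithms beyond lattices. Unstable ground states were treated algorithmically for the random-cluster model in~\cite{BCHPT}.

\subsection{Overview of the algorithms}

\subsubsection{Contour models}
A configuration can follow several patterns at once, so it has no canonical division into phases. We therefore define contours from the outside only. Given $\vp$, we thicken the set of $\vp$-defects and fill in the holes. This gives an exact polymer model with nonnegative weights, each computable in time exponential in the boundary of its contour. Other patterns enter only through upper bounds on these weights, where overcounting does no harm.

\subsubsection{Convergence}
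The main estimate, Proposition~\ref{prop:moment}, bounds an exponential moment of the amount by which the locally visible pattern varies. It starts from the inequality of Kahn~\cite{Kahn} and Galvin and Tetali~\cite{GT}, in the H\"older form used by Lubetzky and Zhao~\cite{LZ}. Refinements of that inequality also underlie~\cite{EG,PS1,PS2}. To reduce its loss we reveal local patterns on a sparse connected set, an idea used for the hard-core model by Hadas and Peled~\cite{HP}. Our remaining loss is only $(2qd)^{-100}$ per vertex, so a contour can be located very crudely, by a net of balls. The truncation argument of Zahradn\'ik~\cite{Zah} and Borgs and Imbrie~\cite{BI} then shows that each pattern either has a convergent expansion or contributes negligibly.

\subsubsection{Counting and sampling}
For each pattern the algorithm computes the weights of contours of logarithmic size and tests the convergence criterion numerically. It discards the patterns that fail. For the others it truncates the cluster expansion and samples contours one at a time, as in~\cite{HPR,JKP}.

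\subsection{Organization and conventions}

Sections~\ref{sec:cluster} and~\ref{sec:contour} set up the polymer models. Section~\ref{sec:peierls} proves the Peierls estimate, and Section~\ref{sec:conv} deduces convergence. Section~\ref{sec:alg} gives the algorithms for one pattern, and Section~\ref{sec:torus} combines them on the torus.

From now on we assume~\eqref{eq:cond} with a sufficiently large absolute constant $C$. We write $\T=\T_n^d$, with $n$ even and large in terms of $q$ and $d$; smaller tori are handled by enumeration. Put
\[
N=n^d,\quad D=2d,\quad \tau=(qD)^{-100},\quad C_0=2\cdot10^{12},\quad \delta=\frac{C_0\log(qD)}{D}\le\delta_0 .
\]
For $\vp=(P,P^*)$ let $E_\vp=-\frac12\log(\lam(P)\lam(P^*))$. In the analysis we scale the activities so that $\min_\vp E_\vp=0$. Implicit constants may depend on $q$ and $d$. Arithmetic on the parameters has unit cost; for rational parameters the bit complexity is polynomial as well.

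The neighborhood of $v$ is $\cN(v)$, and $B_r(X)$ is the set of vertices within graph distance $r$ of $X$. Thus $|B_r(X)|\le(qD)^r|X|$. A set is \emph{$r$-linked} if joining its points at distance at most $r$ makes it connected. A graph of maximum degree $h$ has at most $(eh)^k$ connected vertex sets of size $k+1$ containing a given vertex~\cite{BCKL}.

\section{Cluster expansions and approximate counting}\label{sec:cluster}

\subsection{Contours}

A \emph{plaquette} is a unit square of $\T$, and a \emph{line} is an axis-parallel cycle of length $n$. For $Y\subseteq\T$, let $\partial Y$ be the edge boundary, $\|Y\|=|\partial Y|$, and $\dex Y=B_1(Y)\setminus Y$. Let $\overline Y$ be the set of vertices of the plaquettes that contain an edge of $\partial Y$, and put
\[
\rim Y=Y\cap\overline Y,\qquad Y^\circ=Y\setminus\overline Y.
\]
Note that $|\overline Y|\le2D\|Y\|$. Call two edges adjacent if they lie on a common plaquette. The components of $\partial Y$ under this relation are its \emph{pieces}.

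\begin{defn}
A \emph{contour} is a nonempty set $F\subset\T$ such that $\partial F$ is a single piece and $F$ meets fewer than half of the lines in each direction. Two contours are \emph{compatible} if no plaquette contains a boundary edge of each. A contour $F$ is a \emph{contour of $Y$} if $Y\cap\overline F=\rim F$.
\end{defn}

For a contour $F$ we have $|F|<N/2$, the set $\overline F$ is connected, and $\rim F$ and $\dex F$ are $2$-linked. If $F$ is a contour of $Y$, then $\partial F$ is a piece of $\partial Y$, so distinct contours of $Y$ are compatible. Moreover $Y$ avoids $\dex F$, so each connected subset of $Y$ is contained in $F$ or disjoint from $F$.

The proof of part (c) below uses the cycle-space argument of Tim\'ar~\cite{Tim}; see~\cite{BCT} for a related treatment of the torus.

\begin{lemma}\label{lem:geom}
\begin{enumerate}[(a)]
\item If $|Y|\le N/2$, then $|Y|\le n\|Y\|/4$, and $Y$ meets at most $\|Y\|$ lines in each direction. Every contour satisfies $|F|\le\|F\|^2$.
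\item If $F$ and $G$ are compatible, then $F\subseteq G^\circ$, or $G\subseteq F^\circ$, or they are disjoint. In the last case $F\cap\overline G=G\cap\overline F=\emptyset$.
\item Suppose that $|Y|<n^{d-1}/(2D)$, or that $Y\subseteq G^\circ$ for a contour $G$. Then $Y$ is covered by its contours. In the second case they all lie in $G^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At most $\|Y\|/2$ lines meet both $Y$ and $Y^c$. The Efron--Stein inequality gives $|Y|/(2N)\le\operatorname{Var}(\one_Y)\le\|Y\|/(8n^{d-1})$. Hence $Y$ meets at most $\|Y\|/2+|Y|/n\le\|Y\|$ lines in each direction. For a contour, the Loomis--Whitney inequality now gives $|F|^{d-1}\le\|F\|^d$.

(b) Consider any two sets $F,G$ whose boundaries are single pieces sharing no plaquette. Each plaquette meeting $\partial G$ lies in $F$ or in $F^c$. These plaquettes have a connected union, so $\overline G\subseteq H$ for some $H\in\{F,F^c\}$. Similarly $\overline F\subseteq H'$ for some $H'\in\{G,G^c\}$. The edges of $\partial H$ lie inside $H'$ and those of $\partial H'$ lie inside $H$. So $H\cup H'$ has no boundary, and
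\begin{equation}\label{eq:cover}
H\cup H'=\T.
\end{equation}
For contours, $(H,H')=(F,G)$ is excluded by size. The other three possibilities are the stated alternatives.

(c) Every piece $\gamma$ of $\partial Y$ meets every plaquette in an even number of edges. Under either hypothesis, some line in each direction avoids $Y$. These lines and the plaquettes generate the cycle space modulo $2$. Hence $\gamma=\partial F_\gamma$ for a set $F_\gamma$ that is unique up to complementation. The symmetric difference of all the $F_\gamma$ is $Y$ or $Y^c$.

In the first case $\|Y\|<n^{d-1}/2$, and we choose $|F_\gamma|\le N/2$. By (a), each $F_\gamma$ is a contour and $\sum_\gamma|F_\gamma|<N/2$. In the second case no plaquette meets both $\gamma$ and $\partial G$, and we choose $F_\gamma$ disjoint from $\overline G$. Since $\overline{F_\gamma}$ meets $Y\subseteq G$, equation~\eqref{eq:cover} gives $F_\gamma\subseteq G^\circ$. So $F_\gamma$ is again a contour.

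In both cases the symmetric difference has fewer than $N/2$ vertices, so it is $Y$. If $F_\gamma$ is maximal under inclusion, then by (b) all the others avoid $\overline{F_\gamma}$, so $F_\gamma$ is a contour of $Y$. These maximal sets cover $Y$. Finally, every contour of $Y$ is one of the $F_\gamma$.
\end{proof}

\subsection{The cluster expansion}

Given weights $u(F)\ge0$, let
\[
\Xi_u(V)=\sum_{\cF}\prod_{F\in\cF}u(F),
\]
where $\cF$ ranges over families of pairwise compatible contours contained in $V$. Let $\nu_u$ be the corresponding probability measure on families when $V=\T$. Put
\[
[u]=\max_{x\in\T}\sum_{F:\,x\in\dex F}u(F)e^{2\tau\|F\|},
\]
and call $u$ \emph{convergent} if $[u]\le\tau^5$.

A \emph{cluster} is a nonempty set of polymers that is connected under incompatibility. We use the original form of the Koteck\'y--Preiss theorem.

\begin{theorem}[Koteck\'y and Preiss~\cite{KP}]
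Consider a finite set of polymers with weights $u$ and a symmetric, reflexive incompatibility relation $\nsim$. Suppose that functions $a,g\ge0$ satisfy
\[
\sum_{G\nsim F}|u(G)|e^{a(G)+g(G)}\le a(F)\quad\text{for all }F.
\]
Let $\Xi[\cB]$ be the partition function of a set $\cB$ of polymers, and let $\Phi(\cC)=\sum_{\cB\subseteq\cC}(-1)^{|\cC\setminus\cB|}\log\Xi[\cB]$. Then $\log\Xi[\cB]=\sum_{\cC\subseteq\cB}\Phi(\cC)$, and $\Phi$ vanishes except on clusters. For every $F$, the sum of $|\Phi(\cC)|\exp\big(\sum_{G\in\cC}g(G)\big)$ over clusters containing a polymer incompatible with $F$ is at most $a(F)$.
\end{theorem}

If $G\nsim F$, then $\dex G$ meets $\overline F$. So convergent weights satisfy the hypothesis with $a(F)=g(F)=\tau\|F\|$. For a vertex $x$ we may add a polymer of weight zero, with $a=\tau^5$, that is incompatible with the contours having $x\in\dex F$. Summing the resulting bounds over $x$ gives
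\begin{equation}\label{eq:kp}
\sum_{\cC}|\Phi(\cC)|e^{\tau\|\cC\|}\le\tau^5N,\qquad\text{where }\|\cC\|=\sum_{F\in\cC}\|F\|.
\end{equation}

\begin{lemma}\label{lem:volume}
Let $u$ be convergent and invariant under parity-preserving translations, and put $p=N^{-1}\log\Xi_u(\T)$. Then $0\le p\le\tau^5$, and for all $V$,
\[
\big|\log\Xi_u(V)-p|V|\big|\le\tau^2\|V\|.
\]
\end{lemma}

\begin{proof}
The bounds on $p$ follow from $\Xi_u\ge1$ and~\eqref{eq:kp}. The support $\bigcup_{F\in\cC}(F\cup\overline F)$ of a cluster is connected, and its size is at most $3D\|\cC\|^2\le3D\tau^{-2}e^{\tau\|\cC\|}$. Spread half of $\Phi(\cC)$ uniformly over the even vertices of the support and half over the odd ones. By invariance, every vertex receives a total of $p$.

Thus only clusters whose support contains an edge of $\partial V$ contribute to $\log\Xi_u(V)-p|V|$. Each contributes at most $|\Phi(\cC)|$ in absolute value. By invariance and~\eqref{eq:kp}, the sum of $|\Phi(\cC)|$ over clusters whose support contains a given vertex is at most $(2/N)\cdot3D\tau^{-2}\cdot\tau^5N\le\tau^2$.
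\end{proof}

\subsection{Algorithms for convergent weights}

The next lemma is the polymer algorithm of~\cite{HPR,JKP} in our notation.

\begin{lemma}\label{lem:polyalg}
The contours with $\|F\|\le m$ can be listed in time $N^{O(1)}e^{O(m)}$. Suppose we are given convergent weights $u$ supported on these contours, with $m=O(\log(N/\eps))$. Then in time $(N/\eps)^{O(1)}$ we can approximate $\log\Xi_u(\T)$ deterministically to within $\eps$, and sample from $\nu_u$ to within $\eps$ in total variation.
\end{lemma}

\begin{proof}
There are $Ne^{O(m)}$ plaquette-connected sets of at most $m$ edges. We list them by adding one edge at a time, and test which of them bound contours.

Consider a cluster with $\|\cC\|\le k$. The union of its boundaries is a plaquette-connected set of at most $k$ edges. Given this union, order its edges and sort the contours by their first edge. There are $2^{O(k)}$ choices for the first edges and the sizes, and then $e^{O(k)}$ choices for the contours. So these clusters can be listed in time $N^{O(1)}e^{O(k)}$, and their values $\Phi(\cC)$ can be computed from the definition within the same bound. By~\eqref{eq:kp}, stopping at $k=\lceil\tau^{-1}\log(N/\eps)\rceil$ causes an error of at most $\tau^5\eps$.

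To sample, decide for each listed contour in turn whether it is present. Its conditional probability is either zero or $u(F)$ times a ratio of two partition functions. Both are obtained from $u$ by setting some weights to zero, so both have convergent weights. There are polynomially many decisions, and it suffices to approximate each probability to within $\eps$ divided by their number.
\end{proof}

\section{Contour models}\label{sec:contour}

A family of contours is \emph{external} if its members are pairwise compatible and disjoint.

\begin{lemma}\label{lem:external}
Let $\Delta\subseteq\T$ and $Y=B_{40}(\Delta)$. For a family $\cF$ of contours, the following are equivalent.
\begin{enumerate}[(i)]
\item $\cF$ is external and covers $\Delta$, and $\rim F\subseteq B_{40}(\Delta\cap F)\subseteq F$ for all $F\in\cF$.
\item $\cF$ is the family of maximal contours of $Y$, and it covers $Y$.
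\end{enumerate}
\end{lemma}

\begin{proof}
Assume (i). Then $\cF$ covers $Y$, and Lemma~\ref{lem:geom}(b) shows that each $F\in\cF$ is a contour of $Y$. Any contour $G$ of $Y$ has a rim vertex in some $F\in\cF$, and the same lemma gives $G\subseteq F$. This proves (ii). Conversely, the maximal contours of $Y$ form an external family. Each ball $B_{40}(z)$ with $z\in\Delta$ is contained in or disjoint from each of them, and (i) follows.
\end{proof}

Fix a pattern $\vp$. A \emph{$\vp$-filling} of a contour $F$ is an $\omega\in S^F$ whose set $\Delta$ of $\vp$-defects satisfies $\rim F\subseteq B_{40}(\Delta)\subseteq F$. Define
\[
\zeta^\vp(F)=\frac{\sum_{\text{$\vp$-fillings }\omega}w(\omega)}{\prod_{v\in F}\lam(\vp(v))},\qquad
\Xi^\vp(V)=\sum_{\cF\text{ external in }V}\ \prod_{F\in\cF}\zeta^\vp(F),
\]
where $w(\omega)$ is the weight on the subgraph induced by $F$.

For an external family $\cF$, let $\Omega^\vp(\cF)$ consist of the configurations that restrict to a $\vp$-filling on each $F\in\cF$ and follow $\vp$ elsewhere. By Lemma~\ref{lem:external} these sets are disjoint. Denote their union by $\Omega^\vp$.

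Call an edge $uv$ \emph{violated} if $A(\sigma_u,\sigma_v)<1$. A violated edge has a defect as an endpoint, so for $\sigma\in\Omega^\vp(\cF)$ it lies inside a member of $\cF$. Therefore
\begin{equation}\label{eq:rep}
w(\Omega^\vp(\cF))=e^{-E_\vp N}\prod_{F\in\cF}\zeta^\vp(F),\qquad
Z^\vp:=w(\Omega^\vp)=e^{-E_\vp N}\,\Xi^\vp(\T).
\end{equation}

As usual in Pirogov--Sinai theory, put
\[
K^\vp(F)=\zeta^\vp(F)/\Xi^\vp(F^\circ).
\]
A plaquette that meets $F^\circ$ is contained in $F$. With Lemma~\ref{lem:geom}(b), this shows that a compatible family consists of an external family of maximal members $F$, together with an arbitrary compatible family in each $F^\circ$. Induction on $|V|$ gives
\begin{equation}\label{eq:polymer}
\Xi^\vp(V)=\Xi_{K^\vp}(V).
\end{equation}
It also follows that under $\nu_{K^\vp}$ the family of maximal members has law proportional to $\prod_F\zeta^\vp(F)$.

\begin{lemma}\label{lem:exact}
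In time $N^{O(1)}e^{O(\|F\|)}$ we can compute $K^\vp(F)$ and, if it is positive, sample a $\vp$-filling of $F$ with probability proportional to its weight.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:geom}(c) and~\ref{lem:external}, $\Xi^\vp(F^\circ)$ is given by the formula for $\zeta^\vp(F)$ with the constraint on $\omega$ replaced by $B_{40}(\Delta)\subseteq F^\circ$. Both quantities are thus sums over $S^F$ of products of factors, each of which depends on the spins in a ball of radius $40$. By Lemma~\ref{lem:geom}(a), each hyperplane $\{x_1=j\}$ contains at most $\|F\|$ vertices of $F$. So both sums are traces of products of $n$ transfer matrices, indexed by the spins on $81$ consecutive hyperplanes. The same computation with some spins fixed gives the conditional probabilities needed for sampling.
\end{proof}

\section{The Peierls estimate}\label{sec:peierls}

\subsection{Correct vertices}

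A \emph{diagonal step} changes two distinct coordinates by $\pm1$ each. There are $\nu=2d(d-1)\ge d^2$ such steps. Two vertices at distance $2$ are joined by at most two diagonal steps.

Given $\sigma$, let $\pi_v=\sigma(\cN(v))^{**}$ be the smallest closed set that contains the spins around $v$. Put
\[
\kappa_v=\one\{v\text{ is on a violated edge}\}+\frac1\nu\,\#\{\text{diagonal steps }\xi:\pi_{v+\xi}\ne\pi_v\}.
\]
With $c_0=10^{-7}$, a vertex $x$ is \emph{correct} if $\sum_{v\in B_{12}(x)}\kappa_v\le c_0d$. This depends only on the spins in $B_{15}(x)$.

\begin{lemma}\label{lem:correct}
To each correct vertex $x$ one can assign a side $P_x$ and a set $Q_x\subseteq P_x^*$ with the following properties.
\begin{enumerate}[(a)]
\item On $B_4(x)$, the even spins lie in $P_x$ and the odd spins lie in $Q_x$.
\item If $y$ is a correct neighbor of $x$, then $P_y=P_x$.
\item If $y$ is a neighbor of $x$ and $\sigma$ follows a pattern on $B_3(y)$, then $\sigma$ follows that pattern on $B_4(x)$.
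\end{enumerate}
\end{lemma}

\begin{proof}
Call $v$ \emph{smooth} if $\kappa_v<1/10$. At most $10c_0d$ vertices of $B_{12}(x)$ are not smooth, so every vertex of $B_{11}(x)$ has a smooth neighbor.

We claim that smooth vertices $v,v'\in B_5(x)$ of the same parity have $\pi_v=\pi_{v'}$. They are joined by a path of at most ten diagonal steps inside $B_7(x)$. If $d\le100$, then $c_0d<1/\nu$, so $\kappa$ vanishes on $B_{12}(x)$ and the claim follows.

Let $d>100$, and let $\xi=\xi_1+\xi_2$ be a sum of two independent uniform diagonal steps. Then
\[
\P(\pi_{v+\xi}\ne\pi_v)\le\kappa_v+\E\kappa_{v+\xi_1}\le0.1+c_0d/\nu\le0.11,
\]
and likewise for $v'$. With probability at least $1-4/d$ the two steps use four distinct coordinates, and each such value of $\xi$ has probability $6/\nu^2$. So for consecutive vertices $y,y'$ of the path,
\[
\P(\pi_{y+\xi}\ne\pi_{y'+\xi})\le\frac4d+\frac6{\nu^2}\sum_{z\in B_{12}(x)}\nu\kappa_z\le0.05.
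\]
Since $2(0.11)+10(0.05)<1$, the claim follows.

Let $P_x$ and $Q_x$ be the common values of $\pi_v$ on the smooth odd and smooth even vertices of $B_5(x)$, respectively. Every vertex of $B_4(x)$ has a smooth neighbor, which gives (a).

The ball $B_3(x)$ has at least $\nu>10c_0d(D+1)$ even vertices. So one of them, say $u$, is smooth and has only smooth neighbors. No neighbor $v$ of $u$ is on a violated edge, so $\sigma_v\in\pi_v^*=P_x^*$. Hence $Q_x=\pi_u\subseteq P_x^*$. In particular $P_x$ is a side.

If $y$ is a neighbor of $x$, then $B_2(y)$ contains smooth vertices of both parities. This gives (b). If $\sigma$ follows $(P,P^*)$ on $B_3(y)$, the same vertices show that $P_x\subseteq P$ and $Q_x\subseteq P^*$. Then (c) follows from (a).
\end{proof}

\subsection{An exponential moment bound}

A \emph{marking} of a set of vertices assigns a pattern $\psi_v$ to each vertex of the set, and is constant on connected components. Given $U\subseteq\T$ and a marking $\psi$ of $U^c$, the pair $(\psi,\sigma)$ is \emph{consistent} if $\sigma$ follows $\psi_v$ on $B_1(v)$ for every $v\notin U$. Put
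\[
\hat w(\psi,\sigma)=w(\sigma)\exp\Big(\sum_{v\notin U}E_{\psi_v}\Big),\qquad
\kappa_U(\sigma)=\sum_{v:\,B_2(v)\subseteq U}\kappa_v .
\]

\begin{prop}\label{prop:moment}
Let $U\ne\emptyset$, and suppose that every component of $U^c$ contains a ball of radius $2$. For each $o\notin U$ and each pattern $\vp$,
\[
\sum_{\substack{(\psi,\sigma)\text{ consistent}\\ \psi_o=\vp}}\hat w(\psi,\sigma)\,e^{\delta\kappa_U(\sigma)/100}\le e^{\tau|U|}.
\]
Without the restriction on $\psi_o$ the sum is at most $2^qe^{\tau|U|}$, and this holds also for $U=\T$.
\end{prop}

We prepare for the proof by comparing two measures of the difference between closed sets.

Closed sets form a lattice whose meet is intersection. Let $\dist$ be the graph distance in its Hasse diagram. If $P$ covers $P'$, then $P=(P'\cup\{i\})^{**}$ and $P'=P\cap\{j\}^*$ for some spins $i,j$. The diagram therefore has degree at most $2q$. With $s=3\log(1/\tau)$ we obtain
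\begin{equation}\label{eq:kraft}
\sum_{P\text{ closed}}e^{-s\dist(P,L)}\le1+\tau^2\quad\text{for every closed }L.
\end{equation}

Let $t=\delta+\log(2M)$. For closed sets $P\ne\emptyset$ and $L$, define $\ell(P,L)\in[0,t]$ by
\begin{equation}\label{eq:ell}
e^{-\ell(P,L)}=\frac1{\lam(P)}\sum_{i\in P}\lam_ie^{-t\one\{i\notin L\}}.
\end{equation}
We claim that for sides $P$ and $L$,
\begin{equation}\label{eq:gain}
\ell(P,L)+\ell(L,P)\ge\tfrac\delta2\dist(P,L),\qquad \delta\dist(P,S)\le t.
\end{equation}
A chain of sides has at most $(\log M)/\delta$ steps, and every closed set other than $\emptyset$ and $S$ is a side. This gives the second bound. For the first, it suffices to show that $\ell(P,L)\ge\frac\delta2\dist(P,P\cap L)$. If $P\cap L=\emptyset$, then $\ell(P,L)=t$ and the bound on chains applies. Otherwise $x=\lam(P\cap L)/\lam(P)\ge1/M\ge2e^{-t}$, and
\[
e^{-\ell(P,L)}\le x+\tfrac12x(1-x)\le\sqrt x\le e^{-\frac\delta2\dist(P,P\cap L)}.
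\]

For weak interactions we need a version of $\pi_v$ that tolerates a few exceptional neighbors. Let $L_\star=\log(MD)$ and $T=\lfloor C_0L_\star/b\rfloor$. If $T\ge1$, then $b\le C_0L_\star$, so the minimum in~\eqref{eq:cond} is its second term. Hence
\begin{equation}\label{eq:T}
T\ge1\quad\Longrightarrow\quad b\ge\frac{CL_\star M\log M}{D}\quad\text{and}\quad T\le\frac{C_0}{C}\,\frac{D}{M\log M}.
\end{equation}
For $\eta\in S^D$ define
\[
h_j=\#\{u:A(j,\eta_u)<1\},\quad J=\{j:h_j\le T\},\quad\Pi=J^*,\quad k=\#\{u:\eta_u\notin\Pi\}.
\]
Then $k\le qT<D$, so $\Pi\ne\emptyset$. Thus $\Pi$ is a side if $J\ne\emptyset$, and $\Pi=S$ otherwise. For hard constraints one has $T=k=0$, and $\Pi$ is just the closure of the set of spins in $\eta$.

\begin{lemma}\label{lem:onesite}
Given closed sets $L_0,L_1,\dots,L_D$, put
\begin{align*}
g(\eta)&=\sum_{u=1}^D\big(\ell(\Pi,L_u)-t\one\{\eta_u\notin L_u\}\big)-s\dist(\Pi,L_0)+tk+\delta D\one\{k>0\},\\
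z(\eta)&=\sum_{j\in S}\lam_je^{2t\one\{j\notin J\}}\prod_{u=1}^DA(j,\eta_u).
\end{align*}
Then $\sum_\eta z(\eta)^De^{g(\eta)}\prod_u\lam_{\eta_u}\le e^{3\tau^2}$.
\end{lemma}

\begin{proof}
Let $\alpha=e^{2t-b(T+1)}$. Since $2\delta\le C_0L_\star/2$ and $b(T+1)\ge C_0L_\star$, we have $M^2\alpha\le\tau^2/D$. If $J\ne\emptyset$, then $J\subseteq\Pi^*$ gives
\[
z(\eta)\le\lam(\Pi^*)\Big(1-\frac1M\sum_{j\in J}(1-e^{-bh_j})+M\alpha\Big),
\]
where $bh_j$ is read as $0$ if $h_j=0$. If $J=\emptyset$, then $\lam(\Pi)z(\eta)\le\lam(S)^2\alpha\le M^2\alpha$, because our scaling forces $\min_i\lam_i\le1$. Patterns have weight at most $1$, so in both cases
\begin{equation}\label{eq:z}
\big(\lam(\Pi)z(\eta)\big)^D\le\exp\Big(\tau^2-\frac DM\sum_{j\in J}(1-e^{-bh_j})\Big).
\end{equation}

Fix $P$ and consider the $\eta$ with $\Pi=P$. Assign each position $u$ with $\eta_u\notin P$ to a spin $j\in J$ for which $A(j,\eta_u)<1$. At most $h_j\le T$ positions are assigned to $j$. Fix the assignment, apply~\eqref{eq:z} with $h_j$ replaced by the number of positions assigned to $j$, and sum over each $\eta_u$ with weight $\lam_{\eta_u}/\lam(P)$. An unassigned position contributes $1$ by~\eqref{eq:ell}, and an assigned position contributes at most $Me^{2t}$. Summing over assignments, the contribution of $P$ is at most
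\begin{equation}\label{eq:theta}
e^{\tau^2-s\dist(P,L_0)}\Big(1+e^{\delta D}\sum_{i=1}^T\theta_i\Big)^q,\qquad
\theta_i=\binom Di(Me^{2t})^ie^{-\frac DM(1-e^{-bi})}.
\end{equation}

Suppose that $T\ge1$. By~\eqref{eq:T}, $D/M\ge(C/C_0)\log M$. Taking $C$ large therefore makes $L_\star=2\log M+\log(D/M)$ an arbitrarily small fraction of $D/M$. In particular $\delta\le1$ and $Me^{2t}\le M^8$, so
\[
\theta_i\le(eDM^8/i)^i\exp\Big(-\frac D{2M}\min\{1,bi\}\Big).
\]
If $bi\le1$, then~\eqref{eq:T} gives $\theta_i\le e^{(9-C/3)L_\star}$. If $bi>1$, we use that $i\log(eDM^8/i)$ increases with $i$. By~\eqref{eq:T},
\[
i\log\frac{eDM^8}{i}\le\frac{C_0D}{CM\log M}\log\frac{eCM^9\log M}{C_0}\le\frac D{4M},
\]
so $\theta_i\le e^{-D/(4M)}$. In both cases $\theta_i\le e^{-2C_0L_\star}$ for large $C$.

Hence $qe^{\delta D}\sum_i\theta_i\le De^{-C_0L_\star}\le\tau^2$, and this is trivial if $T=0$. Now sum~\eqref{eq:theta} over $P$ using~\eqref{eq:kraft}.
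\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moment}]
For $v\in U$, let $J_v,\Pi_v,k_v$ be the quantities defined above for $\eta=\sigma|_{\cN(v)}$, and call $v$ \emph{wild} if $\sigma_v\notin J_v$. For $v\notin U$, let $\Pi_v$ be the side that $\psi_v$ prescribes on $\cN(v)$, let $k_v=0$, and declare $v$ not wild. We call $\Pi_v$ the label of $v$. We first work with the labels of the odd vertices.

\emph{Step 1: a sparse set.}
Choose $j$ with $d/2<2^j\le d$, and vectors $a_1,\dots,a_d$ that exhaust $\mathbb F_2^j$. Since $n$ is even, the map $x\mapsto\sum_ix_ia_i$ is well defined on $\T$. It takes every value on every neighborhood. Its smallest level set among the odd vertices is therefore a set $R$ with $|R|\le N/d$ that contains a neighbor $r(u)$ of every even vertex $u$.

For odd $v$, choose $r(v)\in R$ within distance $2$ of $v$. The set $R$ is $4$-linked, so we can choose a tree $\cT$ on $R$ whose edges join vertices at distance at most $4$. Call $(R,r,\cT)$ a \emph{scheme}.

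\emph{Step 2: H\"older's inequality.}
For odd $v$ put
\[
g_v=\sum_{u\in\cN(v)}\big(\ell(\Pi_v,\Pi_{r(u)})-t\one\{\sigma_u\notin\Pi_{r(u)}\}\big)-s\dist(\Pi_v,\Pi_{r(v)})+tk_v+\delta D\one\{k_v>0\}.
\]
Let $n_{\rm w}$ be the number of wild odd vertices, and define
\[
\Psi=\frac1D\sum_{v\text{ odd}}g_v+2tn_{\rm w}-s\sum_{xy\in\cT}\dist(\Pi_x,\Pi_y),\qquad
w_{\rm odd}=w(\sigma)\prod_{v\notin U,\ v\text{ odd}}e^{2E_{\psi_v}}.
\]
We claim that the sum over consistent pairs with $\psi_o=\vp$ satisfies
\begin{equation}\label{eq:scheme}
\sum w_{\rm odd}\,e^{\Psi}\le e^{\tau|U|}.
\end{equation}

Fix $\psi$ and the labels on $R$. Substitute these fixed values for all occurrences of $\Pi_{r(\cdot)}$, and set the tree term aside. Enlarge the sum over $\sigma$ by keeping only the consistency constraints for odd $v\notin U$. Summing over the odd spins then leaves a product of functions $f_v(\sigma|_{\cN(v)})$, one for each odd $v$. Every even spin occurs in exactly $D$ of them. The generalized H\"older inequality~\cite{Fin} gives
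\[
\sum_{\sigma|_{\rm even}}\ \prod_{u\text{ even}}\lam_{\sigma_u}\prod_{v\text{ odd}}f_v(\sigma|_{\cN(v)})
\le\prod_{v\text{ odd}}\Big(\sum_{\eta\in S^{\cN(v)}}f_v(\eta)^D\prod_u\lam_{\eta_u}\Big)^{1/D}.
\]
For $v\in U$ the inner sum is at most $e^{3\tau^2}$, by Lemma~\ref{lem:onesite}. For $v\notin U$, equation~\eqref{eq:ell} shows that it is at most $(\lam(\Pi_v)\lam(\Pi_v^*)e^{2E_{\psi_v}})^D=1$.

It remains to sum the tree term over $\psi$ and the labels on $R$. Every component of $U^c$ contains a vertex of $R$, and the label of that vertex determines the pattern of the component. Identify the vertices of $\cT$ that lie in the same component of $U^c$. The resulting connected graph has at most $(D+1)|U|$ vertices. Keep only a spanning tree of it, rooted at the component of $o$. Summing from the leaves with~\eqref{eq:kraft} gives at most $(1+\tau^2)^{(D+1)|U|}$. Since $(D+4)\tau^2\le\tau$, this proves~\eqref{eq:scheme}. If no pattern is prescribed, we take any root and pay a factor $2^q$ for its label.

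\emph{Step 3: averaging over schemes.}
Fix $(\psi,\sigma)$, and move the scheme by a uniformly random parity-preserving automorphism of $\T$. These automorphisms act transitively on edges, and on ordered pairs of odd vertices that differ by a diagonal step. Let
\[
m_{\rm odd}=\frac1\nu\sum_{v\text{ odd}}\ \sum_{\text{diagonal steps }\xi}\dist(\Pi_v,\Pi_{v+\xi}).
\]
The mean of $\dist$ over such pairs is $2m_{\rm odd}/N$. A label that is not a side equals $S$ and belongs to a wild vertex. So by~\eqref{eq:gain} the mean of $\ell$ over these pairs is at least $(\delta m_{\rm odd}/2-tn_{\rm w})/N$. We now estimate the terms of $\E\Psi$.
\begin{itemize}
\item For each even $u$, exactly $D-2\ge D/2$ of its neighbors differ from $r(u)$ by a diagonal step. Since $\ell\ge0$, the terms with $\ell$ contribute at least $\delta m_{\rm odd}/8-tn_{\rm w}/4$.
\item The expected number of even $u$ with $\sigma_u\notin\Pi_{r(u)}$ is $D^{-1}\sum_{v\text{ odd}}k_v$. So these terms cancel the terms $tk_v$.
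\item Each pair $(v,r(v))$ is joined by at most two diagonal steps, and each edge of $\cT$ by at most four. By the triangle inequality, the terms with $s$ cost at most
\[
s\Big(\frac ND+\frac{4N}d\Big)\frac{2m_{\rm odd}}N=\frac{18s}{D}m_{\rm odd}\le\frac\delta{16}m_{\rm odd}.
\]
\end{itemize}
Let $m'_{\rm odd}$ be the number of odd vertices that are wild or have $k_v>0$. Since $t\ge\delta$, we obtain $\E\Psi\ge\frac\delta{16}(m_{\rm odd}+m'_{\rm odd})$. Averaging~\eqref{eq:scheme} and applying Jensen's inequality gives
\begin{equation}\label{eq:odd}
\sum w_{\rm odd}\exp\big(\tfrac\delta{16}(m_{\rm odd}+m'_{\rm odd})\big)\le e^{\tau|U|}.
\end{equation}

\emph{Step 4: both parities.}
The same bound holds with the parities exchanged. If $v\in U$ is not wild and $k_v=0$, then $J_v=\sigma(\cN(v))^*$. In that case $\Pi_v=\pi_v$ and $v$ is on no violated edge. Hence
\[
\kappa_U\le m_{\rm odd}+m_{\rm even}+3(m'_{\rm odd}+m'_{\rm even}).
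\]
Since $\hat w=\sqrt{w_{\rm odd}w_{\rm even}}$, the Cauchy--Schwarz inequality applied to~\eqref{eq:odd} and its even counterpart completes the proof.
\end{proof}

\subsection{Shells}\label{sec:shell}

We now describe how to separate a group of incorrect vertices from the rest of a configuration. The construction will be used for contours and again for the whole torus. Its input consists of:
\begin{itemize}
\item a configuration $\sigma$ and a set $\cB$ of incorrect vertices;
\item a marking $\psi$ of $\cB^c$ such that $\sigma$ follows $\psi_v$ at each $v\notin\cB$;
\item a family $\cG$ of disjoint contours of $Y=B_{45}(\cB)$.
\end{itemize}
Put $\Gamma=\cB\setminus\bigcup\cG$. Balls are connected, so $B_{45}(\Gamma)$ avoids $\bigcup\cG$, and $B_{45}(\cB\setminus\Gamma)\subseteq\bigcup\cG$.

\begin{lemma}\label{lem:clean}
\begin{enumerate}[(a)]
\item If $\Gamma_1$ is a $100$-linked component of $\Gamma$, then every contour of $B_{45}(\Gamma_1)$ is a contour of $Y$.
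\item We can redefine $\psi$ on $\bigcup\cG$ so that it becomes a marking of $\Gamma^c$, and find an external family $\cF$ inside $\bigcup\cG$, with the following properties. On each $F\in\cF$ the marking is constant, and $\sigma|_F$ is a filling for that pattern. At each $v\notin\Gamma\cup\bigcup\cF$, the configuration follows $\psi_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Y_1=B_{45}(\Gamma_1)$. It suffices to show that no plaquette meets both $Y_1$ and $Y\setminus Y_1$. The set $B_{45}(\Gamma\setminus\Gamma_1)$ is at distance more than $10$ from $Y_1$. A plaquette meeting both $Y_1$ and some $G\in\cG$ would lie in $\overline G$. This is impossible, since $Y$ and $G$ agree on $\overline G$.

(b) Let $G\in\cG$. The set $B_{45}(\dex G)$ is connected and avoids $\cB$, so $\psi$ has a constant value $\vp$ on it. Set $\psi=\vp$ on $G$. The set $\Delta_G$ of $\vp$-defects in $G$ is at distance more than $45$ from $G^c$, so $B_{40}(\Delta_G)\subseteq G^\circ$. By Lemmas~\ref{lem:geom}(c) and~\ref{lem:external}, the maximal contours of $B_{40}(\Delta_G)$ lie in $G^\circ$, cover $\Delta_G$, and carry $\vp$-fillings. Let $\cF$ consist of these contours for all $G\in\cG$.
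\end{proof}

Suppose that $\Gamma\ne\emptyset$. Choose a maximal set $X\subseteq\Gamma$ with pairwise distances at least $25$, so that $\Gamma\subseteq B_{24}(X)$. Put
\[
W=B_{45}(X),\qquad U=\T\setminus B_2\big(\T\setminus B_{30}(X)\big).
\]
Then $B_{28}(X)\subseteq U\subseteq B_{30}(X)$, and $U$ satisfies the hypothesis of Proposition~\ref{prop:moment}. With $\psi$ as in Lemma~\ref{lem:clean}(b), we call $\mathsf s=(X,\psi|_{U^c},\sigma|_W)$ a \emph{shell} of $\sigma$.

A \emph{completion} of $\mathsf s$ is a configuration $\sigma'$ that agrees with $\sigma$ on $W$ and follows $\psi_v$ at each $v\notin W$. Put $\hat w(\mathsf s)=\sum_{\sigma'}\hat w(\psi|_{U^c},\sigma')$, where the sum is over completions.

Since $W$ avoids $\bigcup\cG$, a completion follows the marking at every vertex outside $\Gamma$. It is therefore consistent with $\psi|_{U^c}$. The points of $X$ remain incorrect in it, and the balls of radius $12$ around them are disjoint. Hence $\kappa_U(\sigma')\ge c_0d|X|$. Our constants satisfy $e^{-\delta c_0d/100}=\tau^{10}$ and $\tau|U|\le|X|$. So for fixed $X$, $o\notin U$ and $\vp$, Proposition~\ref{prop:moment} gives
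\begin{equation}\label{eq:shellsum}
\sum_{\mathsf s\text{ with given }X,\ \psi_o=\vp}\hat w(\mathsf s)\le(e\tau^{10})^{|X|}.
\end{equation}
Without the condition on $\psi_o$, the bound has an extra factor $2^q$.

The remaining part of a configuration will be controlled by the inequality
\begin{equation}\label{eq:H}
\Xi^\vp(V)\le\exp\big((f+E_\vp)|V|+\tau\|V\|\big)\quad\text{for all patterns }\vp.
\end{equation}
In Section~\ref{sec:conv} we prove it by induction, for a suitable $f\ge0$.

\begin{lemma}\label{lem:shell}
Let $\mathsf s$ be a shell and $U\subseteq V\subseteq\T$. Suppose that $f\ge0$ and that~\eqref{eq:H} holds for all sets with fewer than $|V|$ vertices. Then the configurations that give rise to $\mathsf s$ with $\bigcup\cG\subseteq V$ have total weight at most
\[
\hat w(\mathsf s)\exp\Big(f|V|+\tau\|V\|+\tau D|W|-\sum_{v\notin V}E_{\psi_v}\Big).
\]
\end{lemma}

\begin{proof}
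Let $V_\vp=\{v\in V\setminus W:\psi_v=\vp\}$. The family $\cF$ of Lemma~\ref{lem:clean} splits into external families in the sets $V_\vp$. Every violated edge lies inside $W$ or inside a member of $\cF$. As in~\eqref{eq:rep}, the total weight is therefore at most
\[
\sum_{\text{completions }\sigma'}w(\sigma')\prod_\vp\Xi^\vp(V_\vp)
=\hat w(\mathsf s)\exp\Big(-\sum_{v\notin U}E_{\psi_v}\Big)\prod_\vp\Xi^\vp(V_\vp).
\]
Different sets $V_\vp$ are not adjacent, so $\sum_\vp\|V_\vp\|\le\|V\|+D|W|$. Apply~\eqref{eq:H} to each $V_\vp$, and use that $f$ and all $E_\vp$ are nonnegative.
\end{proof}

\subsection{Bounds on contour weights}

\begin{prop}\label{prop:peierls}
There are numbers $\rho^\vp(F)\ge0$, invariant under parity-preserving translations, with the following properties.
\begin{enumerate}[(a)]
\item For every vertex $o$, we have $\sum_{F:\,o\in\dex F}\rho^\vp(F)e^{4\tau\|F\|}\le\tau^6$.
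\item If $f\ge0$ and~\eqref{eq:H} holds for all sets with fewer than $|F|$ vertices, then $\zeta^\vp(F)\le\rho^\vp(F)e^{(f+E_\vp)|F|}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sigma\in\Omega^\vp(\{F\})$, and let $\Delta$ be its set of $\vp$-defects. Let $\cB$ be the set of incorrect vertices in $B_3(\Delta)$. By Lemma~\ref{lem:correct}(c), every vertex of $B_3(\Delta)$ with a neighbor outside $B_3(\Delta)$ lies in $\cB$. Put $\psi_v=\vp$ outside $B_3(\Delta)$, and $\psi_v=(P_v,P_v^*)$ on $B_3(\Delta)\setminus\cB$. By Lemma~\ref{lem:correct}, this is a marking of $\cB^c$ that $\sigma$ follows. Among the contours of $Y=B_{45}(\cB)$ that lie in $F^\circ$, let $\cG$ be the maximal ones. We apply the construction of Section~\ref{sec:shell} to these data.

Let $y\in\rim F$, and let $z$ be a defect nearest to $y$. Their distance is $39$ or $40$, because $y$ is within distance $2$ of $F^c$. On a shortest path from $y$ to $z$, the vertex $x_y$ at distance $3$ from $z$ lies in $\cB$. The ball $B_{45}(x_y)$ leaves $F$, so $x_y\in\Gamma$. Consequently
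\begin{equation}\label{eq:rim}
\rim F\subseteq B_{61}(X),\qquad\rim F\subseteq B_{40}(\Delta\cap W)\subseteq F.
\end{equation}

Since $\rim F$ is $2$-linked, all the vertices $x_y$ lie in one $100$-linked component of $\Gamma$. Suppose that $\Gamma_1$ were another component. The balls of radius $45$ around its points meet $F$ and avoid $\rim F$, so they lie in $F^\circ$. By Lemmas~\ref{lem:geom}(c) and~\ref{lem:clean}(a), $\Gamma_1$ would be covered by contours of $Y$ inside $F^\circ$, and hence by $\cG$. This contradicts the definition of $\Gamma$. So $\Gamma$ is $100$-linked and $X$ is $148$-linked.

We also have $U\subseteq B_{33}(\Delta)\subseteq F$, and $\psi=\vp$ outside $F$. By~\eqref{eq:rim} and the choice of $\tau$,
\begin{equation}\label{eq:size}
4\tau\|F\|+\tau D|W|\le|X|.
\end{equation}
Define $\rho^\vp(F)=\sum_{\mathsf s}\hat w(\mathsf s)e^{|X|}$, where the sum is over all shells obtained in this way from some $\sigma\in\Omega^\vp(\{F\})$ and some choice of $X$. This definition is invariant under parity-preserving translations. Lemma~\ref{lem:shell} with $V=F$, together with~\eqref{eq:rep} and~\eqref{eq:size}, gives (b).

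For fixed $\vp$, a shell determines $\Delta\cap W$. By~\eqref{eq:rim} and Lemma~\ref{lem:external} it then determines $F$, as the unique maximal contour of $B_{40}(\Delta\cap W)$. So each shell occurs at most once in the sum in (a). If $o\in\dex F$, then $o\notin U$, $\psi_o=\vp$, and $X\cup\{o\}$ is $148$-linked. By~\eqref{eq:shellsum} and~\eqref{eq:size}, the sum in (a) is at most
\[
\sum_{k\ge1}\big(e(qD)^{148}\big)^k(e^3\tau^{10})^k\le\tau^6.\qedhere
\]
\end{proof}

\section{Convergence of the cluster expansion}\label{sec:conv}

Call a pattern $\vp$ \emph{stable} on $\T$ if $[K^\vp]\le\tau^6$. Following~\cite{Zah,BI}, we introduce truncated weights
\[
\tilde K^\vp(F)=\min\big\{K^\vp(F),\,\rho^\vp(F)e^{2\tau\|F\|}\big\}.
\]
Proposition~\ref{prop:peierls}(a) gives $[\tilde K^\vp]\le\tau^6$. Put
\[
p_\vp=N^{-1}\log\Xi_{\tilde K^\vp}(\T),\qquad f=\max_\vp(p_\vp-E_\vp),\qquad a_\vp=f+E_\vp-p_\vp.
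\]
Then $f\ge0$ and $\min_\vp a_\vp=0$.

\begin{theorem}\label{thm:conv}
With this $f$, inequality~\eqref{eq:H} holds for every $V\ne\T$. Moreover:
\begin{enumerate}[(a)]
\item Some stable pattern satisfies $E_\vp\le\tau^5$ and $Z^\vp=e^{fN}$. In particular $Z\ge e^{fN}$.
\item Every unstable pattern satisfies $Z^\vp\le2Ne^{-\tau n^{d-1}/2}Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $V\subseteq\T$, and assume~\eqref{eq:H} for all smaller sets. Fix $\vp$ and drop it from the notation. Proposition~\ref{prop:peierls}(b) gives $\zeta(F)\le\rho(F)e^{(a+p)|F|}$ for every contour $F\subseteq V$. By~\eqref{eq:polymer} and Lemma~\ref{lem:volume},
\[
\Xi(F^\circ)\ge\Xi_{\tilde K}(F^\circ)\ge e^{p|F^\circ|-\tau^2\|F^\circ\|}\ge e^{p|F|-\tau\|F\|}.
\]
The last step uses $p\le\tau^5$, $|\rim F|\le2D\|F\|$ and $\|F^\circ\|\le D|\rim F|$. Therefore
\begin{equation}\label{eq:light}
a|F|\le\tau\|F\|\quad\Longrightarrow\quad K(F)=\tilde K(F).
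\end{equation}

Call $F$ \emph{heavy} if $a|F|^{1/2}>\tau$. By Lemma~\ref{lem:geom}(a), heavy contours have $\|F\|>\tau/a$, and all others satisfy the hypothesis of~\eqref{eq:light}. A contour that contains a heavy contour is heavy.

Group the terms of $\Xi_K(V)$ according to their family $\cH$ of maximal heavy contours, and put $V_\cH=V\setminus\bigcup\cH$. Summing inside the members of $\cH$ and applying Lemma~\ref{lem:volume} to $V_\cH$ gives
\begin{equation}\label{eq:heavy}
\begin{aligned}
\Xi(V)&\le\sum_\cH\Xi_{\tilde K}(V_\cH)\prod_{F\in\cH}\zeta(F)\\
&\le e^{(a+p)|V|+\tau\|V\|}\sum_\cH e^{-a|V_\cH|}\prod_{F\in\cH}\rho(F)e^{\tau\|F\|}.
\end{aligned}
\end{equation}

To bound the last sum, define for any set $V'$
\[
\Sigma(V')=\sum_{\cH}e^{-a|V'_\cH|/2}\prod_{F\in\cH}\rho(F)e^{2\tau\|F\|},
\]
where $\cH$ ranges over families of disjoint heavy contours in $V'$. We claim that $\Sigma(V')\le1$ for $V'\ne\T$. This is clear if $V'=\emptyset$ or $a=0$. Otherwise choose adjacent vertices $x\in V'$ and $o\notin V'$. Either $x$ is not covered by $\cH$, or it lies in a member $F$ with $o\in\dex F$. Remove $x$ in the first case and $F$ in the second. Induction on $|V'|$ and Proposition~\ref{prop:peierls}(a) give
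\[
\Sigma(V')\le e^{-a/2}+\tau^6e^{-2\tau^2/a}\le e^{-a/2}+\tau^4\min\{1,a\}\le1.
\]
Since $a+p=f+E_\vp$, inequality~\eqref{eq:heavy} now gives~\eqref{eq:H} for $V\ne\T$. This completes the induction.

It follows that~\eqref{eq:light} holds for all contours and that~\eqref{eq:heavy} holds for $V=\T$. If $a\le\tau/n$, then $|F|\le n\|F\|$ gives $K=\tilde K$, so $\vp$ is stable. A pattern with $a=0$ has $Z^\vp=e^{fN}$ and $E_\vp\le p\le\tau^5$, which proves (a).

An unstable pattern has $a>\tau/n$. For $V=\T$ and every $\cH$ we then have
\[
\frac a2|V_\cH|+\tau\sum_{F\in\cH}\|F\|\ge\frac{\tau N}{2n}.
\]
Removing one contour from each nonempty $\cH$ shows that $\Sigma(\T)\le1+\tau^6N\le2N$. So~\eqref{eq:heavy} gives $Z^\vp\le2Ne^{fN-\tau n^{d-1}/2}$, and (b) follows from (a).
\end{proof}

\section{Counting and sampling for one pattern}\label{sec:alg}

Let $m=\lceil\tau^{-1}\log(N/\eps)\rceil$ and $K_m^\vp(F)=K^\vp(F)\one\{\|F\|\le m\}$. By Lemmas~\ref{lem:polyalg} and~\ref{lem:exact}, these weights can be computed in time $(N/\eps)^{O(1)}$ for every pattern, stable or not. If they are convergent, the following procedures also run in polynomial time.
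\begin{description}
\item[Count$(\vp)$] Approximate $Z_m^\vp=e^{-E_\vp N}\Xi_{K_m^\vp}(\T)$ to within a factor $e^\eps$.
\item[Sample$(\vp)$] Draw a family from $\nu_{K_m^\vp}$ to within $\eps$, and keep its maximal members. Sample a filling of each of them by Lemma~\ref{lem:exact}. At every other vertex $v$, independently choose $i\in\vp(v)$ with probability proportional to $\lam_i$.
\end{description}

\begin{lemma}\label{lem:onepattern}
If $\vp$ is stable, then $(1-\eps)Z^\vp\le Z_m^\vp\le Z^\vp$, and the output of Sample$(\vp)$ is within $2\eps$ of $\mu(\,\cdot\mid\Omega^\vp)$ in total variation.
\end{lemma}

\begin{proof}
Under $\nu_{K^\vp}$, a contour $F$ is present with probability at most $K^\vp(F)$. So a contour with $\|F\|>m$ is present with probability at most $Ne^{-2\tau m}\le\eps$. The complementary event has probability $Z_m^\vp/Z^\vp$, and conditioning on it gives $\nu_{K_m^\vp}$. If the procedure started from an exact sample of $\nu_{K^\vp}$, its output would have law $\mu(\,\cdot\mid\Omega^\vp)$, by~\eqref{eq:rep} and the remark after~\eqref{eq:polymer}.
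\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:region}, first assertion]
By Theorem~\ref{thm:conv}(a), some pattern $\vp$ is stable for infinitely many even $n$. We show that every such pattern has the required property.

Embed $\Lam$ in a torus with $n>2D|\Lam|$. The contours contained in $\Lam$, and their weights $K^\vp$, do not depend on $n$. So the weights $u(F)=K^\vp(F)\one\{F\subseteq\Lam\}$ satisfy $[u]\le\tau^6$, and the algorithm may use $n=O(|\Lam|)$.

The boundary condition says that $Y=B_{40}(\Delta)$ lies in $\Lam$, where $\Delta$ is the set of defects. By Lemma~\ref{lem:geom}(c), $Y$ is covered by its contours. The connected set $\T\setminus\Lam$ avoids their rims and has more than $N/2$ vertices, so these contours lie in $\Lam$. By Lemma~\ref{lem:external}, the partition function is therefore $\Xi_u(\T)\prod_{v\in\Lam}\lam(\vp(v))$. The two procedures and the proof of Lemma~\ref{lem:onepattern} apply with $u$ in place of $K^\vp$.
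\end{proof}

\section{The torus}\label{sec:torus}

\subsection{Decomposition into stable patterns}

The sets $\Omega^\vp$ can overlap, and they need not cover all configurations. Both effects are small.

\begin{prop}\label{prop:torus}
Let $j(\sigma)$ be the number of stable patterns $\vp$ with $\sigma\in\Omega^\vp$. There is a $c=c(q,d)>0$ such that
\[
\sum_\sigma w(\sigma)\,|j(\sigma)-1|+\sum_{\vp\text{ unstable}}Z^\vp\le e^{-cn^{d-1}}Z.
\]
\end{prop}

\begin{proof}
There are at most $2^q$ patterns, and Theorem~\ref{thm:conv}(b) bounds the weight of $\Omega^\vp$ for each unstable one. It remains to treat the configurations that lie in no $\Omega^\vp$, and the overlaps between stable patterns.

\emph{Configurations in no $\Omega^\vp$.}
Apply the construction of Section~\ref{sec:shell}, with $\cB$ the set of all incorrect vertices, $\psi_v=(P_v,P_v^*)$, and $\cG$ the family of all maximal contours of $B_{45}(\cB)$. If $\Gamma$ were empty, the marking of Lemma~\ref{lem:clean}(b) would be a constant $\vp$, and $\sigma$ would lie in $\Omega^\vp$. So $\Gamma\ne\emptyset$.

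By Lemmas~\ref{lem:geom}(c) and~\ref{lem:clean}(a), every $100$-linked component $\Gamma_1$ of $\Gamma$ has $|B_{45}(\Gamma_1)|\ge n^{d-1}/(2D)$. Also $X\cap\Gamma_1$ is $148$-linked, and $B_{45}(\Gamma_1)\subseteq B_{69}(X\cap\Gamma_1)$. Hence every $148$-linked component of $X$ has at least $\tau n^{d-1}$ points.

Apply Lemma~\ref{lem:shell} with $V=\T$ and then~\eqref{eq:shellsum}, and sum over the components of $X$. The total weight of these configurations is at most
\[
2^qe^{fN}\sum_X(e^2\tau^{10})^{|X|}
\le2^qZ\Big(\exp\Big(N\sum_{k\ge\tau n^{d-1}}\tau^k\Big)-1\Big)\le e^{-\tau n^{d-1}}Z .
\]

\emph{Overlaps.}
Call $\sigma$ \emph{typical for $\vp$} if $\vp$ is the only pattern for which $\sigma$ has at most $\tau N$ defects. A configuration is typical for at most one pattern. So it suffices to show that, for stable $\vp$, a sample of $\mu(\,\cdot\mid\Omega^\vp)$ is typical for $\vp$ with probability $1-e^{-\Omega(n^{d-1})}$.

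Generate the sample from a family $\cF$ with law $\nu_{K^\vp}$. A given set of contours is present with probability at most the product of their weights. With $\theta=\tau/n$, Lemma~\ref{lem:geom}(a) gives
\[
e^{\theta|F|}-1\le\theta|F|e^{\theta|F|}\le\theta\tau^{-2}e^{2\tau\|F\|}.
\]
Hence
\[
\E\exp\Big(\theta\sum_{F\in\cF}|F|\Big)\le\prod_F\big(1+K^\vp(F)(e^{\theta|F|}-1)\big)\le e^{\theta\tau^4N}.
\]
By Markov's inequality, $\cF$ covers at most $\tau N$ vertices, except with probability at most $e^{-\tau^2n^{d-1}/2}$. Condition on such a family. Then there are at most $\tau N$ $\vp$-defects, and the spins outside the family are independent.

Write $\vp=(P,P^*)$, and let $\vp'=(Q,Q^*)$ be another pattern. Either $P\not\subseteq Q$ or $P^*\not\subseteq Q^*$. An intersection of two sides is a side or is empty. So in one parity class, each uncovered vertex is a $\vp'$-defect with probability at least $1-e^{-\delta}\ge1/D$. There are at least $N/4$ such vertices. By the Chernoff bound, there are more than $\tau N$ $\vp'$-defects with probability $1-e^{-\Omega(N)}$.
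\end{proof}

\subsection{Counting and sampling on the torus}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to achieve error $O(\eps)$ for small $\eps$. If $\eps\le e^{-cn^{d-1}}$, we count and sample with the transfer matrix of order $q^{n^{d-1}}$. This takes time polynomial in $n$ and $1/\eps$.

Otherwise, compute $K_m^\vp$ for every pattern, and compute $[K_m^\vp]$ to within a factor $2$. Accept $\vp$ if the computed value is at most $2\tau^6$. Every stable pattern is accepted, and every accepted pattern has convergent weights $K_m^\vp$.

Run Count$(\vp)$ for each accepted pattern, and output the sum of the results. An accepted unstable pattern has $Z_m^\vp\le Z^\vp$. So by Lemma~\ref{lem:onepattern} and Proposition~\ref{prop:torus}, the output is $(1+O(\eps))Z$.

To sample, choose an accepted pattern with probability proportional to its estimate, and run Sample$(\vp)$. An unstable pattern is chosen with probability $O(\eps)$. By Lemma~\ref{lem:onepattern}, the law of the output is within $O(\eps)$ in $\ell^1$ of the measure
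\[
\sum_{\vp\text{ stable}}\frac{Z^\vp}{Z}\,\mu(\sigma\mid\Omega^\vp)=j(\sigma)\mu(\sigma).
\]
By Proposition~\ref{prop:torus}, this measure is within $\eps$ of $\mu$.
\end{proof}

\subsection{Applications}

Every spin system has $\delta_0,b>0$, and the right-hand sides of~\eqref{eq:cond} tend to $0$ as $d\to\infty$. This proves the first assertion of Theorem~\ref{thm:pitch}.

The Potts model has $M=q$ and $b=|\beta|$. If $\beta>0$, the sides are the singletons, so $\delta_0=\infty$. If $\beta<0$, they are the nonempty proper subsets of the colors, so $\delta_0\ge1/q$. In that case the first inequality of~\eqref{eq:cond} holds once $d\ge C'q\log q$, for a larger absolute constant $C'$. This proves Theorem~\ref{thm:potts} and the rest of Theorem~\ref{thm:pitch}.

Stability is preserved by permuting the colors. It is also preserved by exchanging the two sides of a pattern, which amounts to a unit translation. For $\beta>0$, Theorem~\ref{thm:conv}(a) therefore shows that all patterns are stable. For $\beta<0$, an unbalanced partition of the colors has $E_\vp\ge2/q^2>\tau^5$. So the stable pattern of Theorem~\ref{thm:conv}(a) is balanced, and by symmetry all balanced patterns are stable for every large even $n$. The argument of Section~\ref{sec:alg} applies to all these patterns, which completes the proof of Theorem~\ref{thm:region}.

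\section{Conclusions}

\subsection{The range of parameters}
Ideally one would have algorithms for the Potts model on $\T_n^d$ for all $q$, $d$ and $\beta$. We do not prove this. Even in high dimensions, a logarithmic window separates Theorem~\ref{thm:potts} from the uniqueness regime. Our expansion needs the density of defects to be smaller than a fixed negative power of $d$, and we do not expect this in the lower part of that window.

\begin{openprob}
Give polynomial-time counting and sampling algorithms for proper $q$-colorings of $\T_n^d$ whenever $d\ge Cq$.
\end{openprob}

\subsection{Odd tori}
If $n$ is odd and $P\ne P^*$, the pattern $(P,P^*)$ cannot be continued around the torus. Typical colorings should then contain interfaces, which our contours do not describe.

\subsection{Running time}
The exponent in our running time grows with $q$ and $d$, and we have not tried to optimize it. It would be interesting to find samplers running in nearly linear time under~\eqref{eq:cond}, as is known for the low-temperature ferromagnetic Potts model~\cite{GS}.

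\end{document}
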